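\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\gd}{gd}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1).}}

\begin{document}

\title[Hyperbolicity of the Feigenbaum fixed point]{Hyperbolicity of the Feigenbaum fixed point of an arbitrary critical order $\rho\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The period doubling operator is shown to have a hyperbolic fixed point with a one-dimensional unstable manifold for every real critical order $\rho\ge2$. This fixed point depends analytically on $\rho$, and there is no other when $\rho\ge4$.
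\end{abstract}
\maketitle

\section{Introduction}

M. Feigenbaum \cite{Fei}, and independently P. Coullet and C. Tresser \cite{CT}, found numerically that period doubling cascades of interval maps obey scaling laws which depend only on the order of the critical point. To explain this, they conjectured that a certain renormalization operator has a hyperbolic fixed point with exactly one expanding direction. The order need not be an integer.

\begin{definition}
A \emph{unimodal map of order $\rho>1$} is a map $g(x)=F(|x|^\rho)$, where $F$ is real-analytic on $[0,1]$, $F(0)=1$ and $F'<0$. It is \emph{renormalizable} if $\lambda=-F(1)\in(0,1)$ and $g(\lambda)>\lambda$.
\end{definition}

The renormalization $-\lambda^{-1}g(g(\lambda x))$ of such a map corresponds to the function
\[
\cR_\rho F(X)=-\lambda^{-1}F\bigl(F(\lambda^\rho X)^\rho\bigr).
\]

Collet, Eckmann and Lanford proved the conjecture for $\rho$ close to $1$ \cite{CEL}, and Lanford gave a computer assisted proof for $\rho=2$ \cite{Lan}. Computer assisted enclosures of fixed points are available for $\rho=2,3,4$ \cite{BOT1,BOT2}. The theory of Sullivan, McMullen and Lyubich \cite{Sul,McM,Lyu} applies to even integer orders, for which $g$ is holomorphic at the critical point. Cruz and Smania \cite{CS}, and Gorbovickis and Yampolsky \cite{GY}, extended it by perturbation to orders sufficiently close to even integers.

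For general $\rho$, a fixed point was constructed by Epstein \cite{Eps1,Eps2}, and by Martens for any combinatorics \cite{Mar}. Eckmann and Epstein found an expanding eigenvalue \cite{EE}, and Levin and \'Swi\c atek identified the limit $\rho\to\infty$ \cite{LS}. These results do not exclude further eigenvalues on or outside the unit circle.

Here we prove the conjecture for all orders at which $g$ is twice differentiable.

\begin{mainthm}
There is a real-analytic family $F_\rho$, $\rho\ge2$, of fixed points of $\cR_\rho$ with the following property. The compact operator $D\cR_\rho(F_\rho)$ has a simple eigenvalue $\delta_\rho>1$, and the rest of its spectrum lies in the open unit disk. For $\rho\ge4$, $F_\rho$ is the only fixed point of $\cR_\rho$.
\end{mainthm}

The Banach space is specified in Section \ref{sec:op}. Our starting point is the way in which Gaidashev and Winckler \cite{GW}, following Epstein, treat Lorenz maps of arbitrary order. They work with inverse branches, which are Herglotz functions whatever $\rho$ is, and they strengthen the Herglotz bounds by a bound on the nonlinearity which reproduces itself. We apply this idea to the linearized equation. For $2\le\rho\le4$, such a bound, combined with a Hardy inequality, excludes eigenvalues on the unit circle.

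For $\rho>4$ we use the inverse branches to turn such an eigenvalue into a self-similar quadratic differential. For even orders one would then appeal to Thurston's contraction principle (cf.\ \cite{DH,Tsu,LSS}, and the towers of \cite{McM}). For other orders the branches of $z^{1/\rho}$ leave a sector uncovered, and the push-forward has a jump. We repair the jump, and replace the contraction principle by an $L^2$ inequality whose weight is built from the inverse branches. Inserting a sector is a form of grafting, for which $L^2$ methods were used in another setting by Scannell and Wolf \cite{SW}.

We do not treat $1<\rho<2$ or uniqueness for $2<\rho<4$, and we do not claim that the stable manifold contains every infinitely renormalizable map. Apart from Lanford's theorem, the numerical content of the proof consists of evaluations of elementary functions.

\section{The linearized operator on the Epstein class}\label{sec:op}

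Let $F$ be a fixed point of $\cR_\rho$, $\rho\ge2$. Set
\begin{gather*}
\tau=\lambda^\rho,\qquad U=F^{-1},\qquad H=|F|^\rho,\qquad G(X)=H(\tau X),\\
\sigma(z)=-\lambda z,\qquad \varphi(z)=U(-\lambda z)^{1/\rho}.
\end{gather*}
We also write $\tau$ for multiplication by $\tau$. The fixed point equation gives
\begin{equation}\label{fix}
F\circ G=\sigma\circ F,\qquad \tau U=U\circ\varphi,\qquad H\circ H\circ\tau=\tau H.
\end{equation}
Let $X_0$ be the zero of $F$, and put $x_0=X_0^{1/\rho}$, $E=x_0^{1-\rho}$, $X_1=G(1)$. Then $\tau<X_1<X_0$, $G(X_0)=X_0$, $G'(X_0)=-\lambda$, and
\begin{equation}\label{der}
F(\tau X_0)=x_0,\qquad F'(\tau X_0)=-\frac{\lambda E}{\rho\tau},\qquad F'(1)=-\frac{\lambda}{\rho\tau}.
\end{equation}
For an interval $J$ let $\C_J=(\C\setminus\R)\cup J$. We will use three known facts.

\begin{itemize}
\item[a)] Every fixed point, of any order, is in the Epstein class (\cite{Sul}; see \cite[\S1.2]{LS}). That is, $U$ extends univalently to $\C_{(-\lambda,1)}$ and interchanges the half planes. By \eqref{fix}, $U$ then extends univalently to $\C_J$, $J=(-1/\lambda,1/\lambda^2)$, as the linearizer of $\varphi$ at $1$ (see \cite{Eps1,Eps2}). One has $U(-1/\lambda)=X_0/\tau$ and $\varphi(J)=(0,x_0/\lambda)$.
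\item[b)] For $\rho=2$ there is a hyperbolic fixed point with a single expanding eigenvalue $4.669\ldots$. It has $\lambda=0.3995\ldots$ and $F(X)\approx1-1.5276X+0.1048X^2+0.0267X^3$ (\cite{Lan}; \cite{BOT1} gives tight enclosures on $|X-1|<2.5$).
\item[c)] For even integer $\rho$ the fixed point is unique \cite{Sul,McM}.
\end{itemize}

The maps $\sigma$ and $\varphi$ send $[-\lambda,1]$ into itself and strictly contract the hyperbolic metric of $\C_J$. Let $D$ be a thin hyperbolic neighborhood of $[-\lambda,1]$, and let $\Omega=U(D)$. Then $\tau\Omega\Subset\Omega$ and $G(\Omega)\Subset\Omega$. Near $F$, therefore, $\cR_\rho$ is a compact analytic operator, analytic also in $\rho$, on bounded holomorphic functions in $\Omega$ with value $1$ at $0$. Its eigenvalues do not depend on $D$.

Write variations of $F$ as $F'w$ with $w(0)=0$, and let $\phi^*w=(w\circ\phi)/\phi'$. The derivative of $\cR_\rho$ at $F$ is (cf.\ \cite{VSK,EE})
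\begin{equation}\label{lin}
\cB w=\cA w-\frac{w(1)}{\tau}\,w_0,\qquad \cA=\tau^*+G^*,\qquad w_0=\frac{F}{\rho F'}-X.
\end{equation}
By \eqref{fix}, $\cA w_0=w_0$. Since $w_0(0)\ne0$, $\cB$ is the operator induced by $\cA$ modulo $w_0$. We also have
\begin{equation}\label{comm}
\cA F^*=F^*(\varphi^*+\sigma^*),\qquad \cA(1-H^*)=(1-H^*)\tau^*.
\end{equation}

\section{Preliminaries}

\subsection{Herglotz bounds}
If $f$ is a Herglotz function on $\C_{(-A,B)}$ with $f(0)=0$, its integral representation shows that $(A+y)f(y)/y$ is nondecreasing on $(-A,B)$. Take $f(y)=U(1-y)$ and $A=\lambda^{-2}-1$. Comparing the points $y=1\mp1/\lambda$ gives $|U(1/\lambda)|\le U(-1/\lambda)$. By the Schwarz Lemma, $U$ maps a disk with a real diameter into the disk on the image of that diameter. Hence
\begin{equation}\label{disk}
|U(z)|<X_0/\tau\qquad\text{for }|z|<1/\lambda.
\end{equation}
Differentiating at $y=1-x_0$ and using \eqref{der}, we get
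\begin{equation}\label{eta}
\rho\eta\Bigl(1+\frac{\lambda^2\eta}{1-\lambda^2}\Bigr)\ge\lambda,\qquad \eta=\frac1{x_0}-1.
\end{equation}

\subsection{Nonlinearity}
On $[0,1]$ put
\[
N=-F''/F',\qquad S=N'+N^2/2,\qquad \Upsilon=(F'(1)/F')^{1/2}.
\]
Herglotz functions have nonnegative Schwarzian, and $-S$ is the Schwarzian of $F$. Thus $S\ge0$, $\Upsilon'=N\Upsilon/2$ and $\Upsilon''=S\Upsilon/2\ge0$. In particular, the mean of $|F'|$ over an interval is at least the geometric mean of its values at the endpoints. For $[\tau X_0,1]$ this reads
\begin{equation}\label{low}
1/\tau\le X_0+\rho\,(1+x_0/\lambda)\,x_0^{(\rho-1)/2}\le1+\rho(1+1/\lambda).
\end{equation}

\begin{lemma}\label{compact}
The pairs $(\rho,F)$ with $\cR_\rho F=F$ and $\rho$ in a compact subset of $[2,\infty)$ form a compact set.
\end{lemma}
\begin{proof}
The Schwarz Lemma for $\varphi:\C_J\to\C_{(0,1/\lambda)}$ gives $\tau=\varphi'(1)\le\lambda/(1+\lambda)$. With \eqref{low}, this keeps $\lambda$ away from $0$ and $1$. Since $U(1)=0$ and $U(-\lambda)=1$, the univalent maps $U$ form a compact family, and \eqref{fix} passes to the limit. In the limit $g(\lambda)\neq\lambda$, because $g(g(\lambda))=\lambda^2$.
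\end{proof}

\begin{lemma}\label{scal}
If $\rho\ge6$, then $\lambda>5/8$ and $1/\tau<1+2.6\rho$. If $4\le\rho\le6$, then $\lambda>0.565$ and $1/\tau<13.19$.
\end{lemma}
\begin{proof}
For $\lambda\le5/8$ and $\rho\ge4$, the quantity $\lambda^\rho(1+\rho+\rho/\lambda)$ increases with $\lambda$ and decreases with $\rho$. It is less than $1$ at $(\rho,\lambda)=(6,5/8)$ and at $(4,0.53)$. By \eqref{low} this proves the first claim, and also $\lambda>0.53$ for $\rho\ge4$.

If the second claim fails, then $\lambda\le0.651$, and \eqref{eta} gives $\rho\eta>0.48$. Then \eqref{low} yields $1/\tau\le0.66+0.844\rho(1+0.926/\lambda)$. This is false for $\lambda\le0.565$, where the extreme case $\rho=4$ reads $9.81\le9.57$. It is also false for $1/\tau\ge13.19$, where the extreme case $\rho=6$ reads $13.19\le12.94$.
\end{proof}

\subsection{Koebe distortion}
Let $\mathbb S=\{\zeta=s+i\theta:|\theta|<\pi/2\}$. For $\chi$ univalent in $\mathbb S$ and $0\le\theta_1\le\theta_2$, the Koebe theorem gives
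\begin{equation}\label{koebe}
\frac{|\chi'(s+i\theta_2)|^2}{|\chi'(s+i\theta_1)|^2}\le\frac{K(\theta_2)}{K(\theta_1)},\qquad K(\theta)=\frac{1+\sin\theta}{(1-\sin\theta)^3}.
\end{equation}
For $\theta\ge0$ the function $\log K$ is convex, with slope $4$ at $0$. Moreover, $\delta^6K(\pi/2-\delta)/16$ lies in $[0.938,1]$ for $0<\delta\le\pi/2$, and in $[0.984,1]$ for $\delta\le4\pi/11$.

\section{Statement of results}

The Main Theorem follows by continuation in $\rho$ from two statements.

\begin{thmA}
If $\rho>4$ and $F$ is any fixed point, then $\cB$ has no eigenvalue on the unit circle.
\end{thmA}

\begin{thmB}
Let $2\le\rho\le4$, and let $F$ be a fixed point such that
\begin{equation}\label{hyp}
\lambda^{\rho-1}(\rho+\lambda)\le1,\qquad \tau|N|\le0.06\ \text{ on }[0,\tau].
\end{equation}
Then

i) both inequalities in \eqref{hyp} are strict;

ii) $\cB$ has no eigenvalue on the unit circle.
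\end{thmB}

Theorem A occupies Sections \ref{sec:qd} and \ref{sec:strip}, and Theorem B Section \ref{sec:nl}. The continuation is carried out in Section \ref{sec:end}.

\section{A self-similar quadratic differential}\label{sec:qd}

In this section and the next, $\rho>4$. Set $m=\lceil\rho/2\rceil-1\ge2$, $j=\lfloor m/2\rfloor$, and
\[
h=\frac\pi2-\frac{m\pi}\rho,\qquad p=\frac{j\pi}\rho,\qquad b=\log\frac1\lambda,\qquad k=\frac{2\pi}b.
\]
Then $0<h\le p$ and $h+2p\le\pi/2$, so $h\le\pi/6$ and $h+p\le\pi/3$. We call $\{|\theta|<h\}$ the \emph{gap} and $\{h<|\theta|<h+p\}$ the \emph{collar}. In formulas on the collar, upper signs refer to $\theta>0$.

For $f$ bounded and holomorphic on $|\theta|\le\pi/3$, define $Tf$ on the collar by the multiplier
\[
Te^{i\xi\zeta}=e^{\pm(h+p)\xi}\,\frac{\sinh h\xi}{\sinh p\xi}\,e^{i\xi\zeta}.
\]
On each horizontal line, $Tf$ is the convolution of $f(s+i\pi/3)+f(s-i\pi/3)$ with a Schwartz function. Hence $Tf$ is bounded and holomorphic, and $T$ respects bounded pointwise convergence. Since
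\begin{equation}\label{1T}
(1+T)e^{i\xi\zeta}=\frac{\sinh(h+p)\xi}{\sinh p\xi}\,e^{i\xi(\zeta\mp ih)},
\end{equation}
the function $f+Tf$ takes equal values at $s\pm ih$. The function $Tf$ takes equal values at $s\pm i(h+p)$.

A \emph{weight} is a function $\omega=\sum|\chi'|^2$ on $\mathbb S$, with each $\chi$ univalent, which is $b$-periodic, even in $\theta$, and whose mean $\bar\omega(\theta)$ over $s$ satisfies $\int_0^h\bar\omega\,d\theta\le p$.

\begin{prop}\label{qd}
Suppose that $\cB$ has an eigenvalue $\kappa$ with $|\kappa|=1$. Then there exist a weight $\omega$ and a holomorphic function $f\not\equiv0$ on $\mathbb S$, with $f(\zeta+b)=\kappa f(\zeta)$, such that
\begin{equation}\label{ineq}
\iint_{|\theta|<h+p}\frac{|f|^2}{\omega}\le\iint_{h<|\theta|<h+p}\frac{|f+Tf|^2}{\omega+1}.
\end{equation}
Both integrals are over one period. The inequality is strict if $f$ is constant.
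\end{prop}

\begin{proof}
Stars applied to quadratic differentials denote the usual pull-back and push-forward. A differential is called \emph{bounded} if it is $O(|dz/z|^2)$.

\step1 Let $L\ne0$ be a functional with $L\cA=\kappa L$ and $Lw_0=0$. The spectral subspace of $\cA$ for the eigenvalues of modulus at least $1$ is finite-dimensional and contains $w_0$. Choose a finite combination $L_0$ of evaluations at points of $(0,1)$ which agrees with $L$ on this subspace. Then $L_n=\kappa^{-n}L_0\cA^n\to L$ in norm. By avoiding countably many points, we may assume that no $L_n$ charges $X_0$.

Apply $L_n$, $L_nH^*$ and $L_nF^*$ to the function $x\mapsto x/(z(z-x))$, and multiply by $dz^2$. This gives rational differentials $Q_n$, $\hat Q_n$ and $q_n$, with simple poles in $\C$. By \eqref{comm},
\begin{equation}\label{src}
Q_n=\hat Q_n+\kappa^{-n}\tau^n_*Q',\qquad Q'=Q_0-\hat Q_0.
\end{equation}
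Since $(1-H^*)X=-w_0$ and $L_0w_0=0$, the differential $Q'$ is integrable on $\C$.

Similarly, $\kappa q_n=\sigma_*q_{n-1}+\gamma_n$, where $\gamma_n$ comes from $L_{n-1}F^*\varphi^*$. In the sectors $|\arg(\pm iz)|\le\pi/3$ we have, uniformly in $n$, that $\gamma_n=O(|dz|^2/|z|)$ for $|z|\le1$ and that $q_n$ is bounded for $|z|\ge1$. Summing a geometric series, we find that the $q_n$ are uniformly bounded in these sectors. They converge to the differential $q_\infty$ given by $LF^*$, which is holomorphic off $[-\lambda,1]$. Put
\begin{equation}\label{qlim}
q=\lim_{M\to\infty}(\kappa\sigma^*)^Mq_\infty=q_\infty+\sum_{M\ge1}\kappa^{M-1}(\sigma^*)^M\gamma_\infty.
\end{equation}

We claim that $q\ne0$. The differential $\gamma_\infty$ is holomorphic off $\{0\}\cup[g(\lambda),1]$. So the last sum is holomorphic in the disk of radius $g(\lambda)/\lambda>1$, apart from a simple pole at $0$. If $q=0$, then $z^2q_\infty/dz^2$ is entire, bounded, and zero at $0$, hence identically zero. Then $LF^*$ annihilates $x,x^2,\dots$, and $L$ is a multiple of the evaluation at $X_0$. This contradicts $Lw_0=0$.

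\step2 Let $P(z)=(\pm z)^\rho$ for $|\arg(\pm z)|<m\pi/\rho$. It has $2m$ inverse branches $P_i^{-1}$ on $\C\setminus\R$ which commute with conjugation. Their images are disjoint and miss $\Gamma=\{|\arg(\pm iz)|<h\}$.

For a differential $q$, let $q^\flat d\zeta^2$ be the sum of its pull-backs under $z=ie^\zeta$ and $z=-ie^\zeta$. Both substitutions turn $P$ into
\[
\Pi(\zeta)=(-1)^m e^{\rho(\zeta\mp ih)},\qquad \pm\theta>h.
\]
Let $R_n$ be the push-forward of $Tq_n^\flat\,d\zeta^2$ from the collar under $\Pi$. It is a sum over $j$ branches of $\Pi^{-1}$.

The map $\Pi$ identifies the points $s\pm ih$, and also the points $s\pm i(h+p)$. By the matching properties of $T$, the jumps of $P_*q_n$ and $R_n$ across $\R$ cancel. Also, $P_*q_n$ and $\hat Q_n$ have the same poles and residues in $\C^*$. Thus $\hat Q_n-P_*q_n-R_n$ is holomorphic and bounded in $\C^*$, and is $o(|dz/z|^2)$ at $0$. It therefore vanishes.

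Set $u_i=P_i^{-1}\circ U$ and $e_n=q_n-U^*Q_n$. With \eqref{src} we obtain
\begin{equation}\label{ren}
q_n=e_n+U^*\bigl(R_n+\kappa^{-n}\tau_*^nQ'\bigr)+\sum_iu_i^*q_n.
\end{equation}
Let $\Delta=\{|z|<x_0/\lambda\}$. By \eqref{disk}, each $u_i$ maps $\Delta\setminus\R$ into itself. The coefficient of $e_n$ is the value of $L_n$ on
\[
x\mapsto\frac{F(x)}{F'(x)\,z\,(z-F(x))}-\frac{x\,U'(z)^2}{U(z)(U(z)-x)}.
\]
The poles at $z=F(x)$ cancel. Hence $e_n=O(|dz|^2/|z(z-1)|)$ in $\Delta$, uniformly in $n$.

\step3 For a word $\mathbf i$, possibly empty, let $u_{\mathbf i}$ be the corresponding composition. The sets $u_{\mathbf i}(\Gamma)$ are pairwise disjoint. Put
\[
\Psi_M=\{\tau^{-M}Uu_{\mathbf i}\,\sigma^M\}_{\mathbf i},\qquad \Psi=\bigcup_M\Psi_M.
\]
Let $u_+=U^{1/\rho}$ be the principal branch, and let $u_{i'}=-u_i$. By \eqref{fix}, $\tau U=Uu_+\sigma$ and $\sigma u_i=u_{i'}u_+\sigma$. Hence $\Psi_M\subset\Psi_{M+1}$ and $\tau\Psi=\Psi\sigma$, and the sets $\psi(\Gamma)$, $\psi\in\Psi$, are pairwise disjoint.

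Let $\Gamma_M=\Gamma\cap\{\lambda^{M+1}<|z|\le\lambda^M\}$ and $Y_M=\bigcup_{\psi\in\Psi}\psi(\Gamma_M)$. The sets $Y_M=\tau^MY_0$ are pairwise disjoint, so they have finite area in the metric $|dz/z|$.

\step4 Iterate \eqref{ren} on $\Gamma_M$, with $M$ large. The remainder tends to zero in $L^1$, because $q_n$ is integrable on $\Delta$ and the sets $u_{\mathbf i}(\Gamma_M)$ are disjoint. Therefore
\[
\int_{\Gamma_M}\Bigl|q_n-\sum_{\psi\in\Psi_0}\psi^*R_n\Bigr|\le\sum_{\mathbf i}\int_{u_{\mathbf i}(\Gamma_M)}|e_n|+\int_{Y_{M-n}}|Q'|.
\]
By disjointness again, the last term tends to $0$ as $n\to\infty$. The preceding one tends to $0$ as $M\to\infty$, uniformly in $n$. Let $n\to\infty$, apply $(\kappa\sigma^*)^M$, and let $M\to\infty$. By bounded convergence,
\begin{equation}\label{poinc}
q=\sum_{\psi\in\Psi}\psi^*\Pi_*(Tf\,d\zeta^2)\quad\text{on }\Gamma,\qquad f=q^\flat.
\end{equation}
Since $q\neq0$, this shows that $f\not\equiv0$. The relation $\kappa\sigma^*q=q$ gives $f(\zeta+b)=\kappa f(\zeta)$.

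\step5 Let $\mathcal X$ consist of the maps $\chi(\zeta)=\Pi^{-1}\psi(\pm ie^\zeta)$, for both signs, all $\psi\in\Psi$, and all $j$ branches of $\Pi^{-1}$ into the collar. These maps are univalent on $\mathbb S$, and the images of the gap under them are disjoint. The family is invariant under conjugation by $\zeta\mapsto\zeta+b$ and by $\zeta\mapsto\bar\zeta$.

Put $\omega=\sum_{\mathcal X}|\chi'|^2$. Comparing areas gives $\int_0^h\bar\omega\le p$. By the Koebe theorem the series converges locally uniformly in $\mathbb S$. So $\omega$ is a weight, and \eqref{poinc} gives $f=\sum_{\mathcal X}(Tf\circ\chi)\chi'^2$ throughout $\mathbb S$.

Call a letter $i$ a collar letter if the image of $P_i^{-1}$ corresponds to a part of the collar. The letters $i$ and $i'$ are of the same kind, and $+$ is not a collar letter. Hence the subfamily $\mathcal X'$ given by words without collar letters is well defined, and is invariant under conjugation by $\zeta\mapsto\zeta+b$. The images of $\{|\theta|<h+p\}$ under the maps of $\mathcal X'$ are disjoint subsets of the collar.

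Cutting a word at the first collar letter to be applied gives $\mathcal X=\mathcal X'\sqcup(\mathcal X\circ\mathcal X')$. Thus
\[
f=\sum_{\mathcal X'}\bigl((f+Tf)\circ\chi\bigr)\chi'^2,\qquad \omega=\sum_{\mathcal X'}\bigl((\omega+1)\circ\chi\bigr)|\chi'|^2.
\]
The Cauchy--Schwarz inequality yields
\[
\frac{|f|^2}\omega\le\sum_{\mathcal X'}\Bigl(\frac{|f+Tf|^2}{\omega+1}\circ\chi\Bigr)|\chi'|^2,
\]
and integration gives \eqref{ineq}.

If $f$ is constant, then $Tf=hf/p$, and equality would force $\chi'^2>0$, so that $\chi'$ would be constant for every $\chi\in\mathcal X'$. But for $\psi=U$ we have $\chi'\to0$ as $s\to-\infty$.
\end{proof}

\section{An inequality in a strip}\label{sec:strip}

We will show that \eqref{ineq} always holds in the opposite direction. The reason is that the period $b$ is short, so that a weight hardly depends on $s$.

\begin{lemma}\label{const}
Let $\Lambda=\log(K(h+p)/K(h))$. Then
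\[
k>11,\qquad k\Bigl(\frac\pi2-h-\frac p2\Bigr)>11.45,\qquad pk>6.4,\qquad \Lambda\le\min(4.23,\ pk-3.4).
\]
\end{lemma}
\begin{proof}
The first bound follows from $\lambda>0.565$. We have
\[
pk=\frac{2\pi^2j}{\log(1/\tau)},\qquad \frac\pi2-h=\frac mj\,p,\qquad \Lambda\le6\log\frac m{m-j}+0.065.
\]
If $m\ne3$, Lemma \ref{scal} and $\rho\le4j+4$ give $\log(1/\tau)<2.58j$, so $pk>7.65$. If $m=3$, then $1/\tau<21.8$, so $pk>6.4$, while $\Lambda<2.5$. The claims follow.
\end{proof}

\begin{lemma}\label{ripple}
For any weight, $\bar\omega$ is nondecreasing in $|\theta|$, and $|\omega/\bar\omega-1|\le1/40$ for $|\theta|\le h+p/2$.
\end{lemma}
\begin{proof}
As $\omega$ is subharmonic, $\bar\omega$ is convex. It is also even, which proves the first claim.

Let $\theta\ge0$. The function $s\mapsto\omega(s+i\theta)$ continues analytically as $\sum\chi'(s+i\theta)\overline{\chi'(\bar s+i\theta)}$. Shift the contour by $\pm id$ and apply Cauchy--Schwarz. The $n$-th Fourier coefficient is then at most $e^{-|n|kd}\sqrt{\bar\omega(\theta+d)\bar\omega(\theta-d)}$. Therefore
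\[
\Bigl|\frac\omega{\bar\omega}-1\Bigr|\le\frac{2C}{e^{kd}-1},\qquad C=\frac{\sqrt{\bar\omega(\theta+d)\bar\omega(\theta-d)}}{\bar\omega(\theta)}.
\]

If $\theta\ge3\pi/22$, take $d=\frac34(\frac\pi2-\theta)\le2\theta$. Then $C^2\le K(\theta+d)/K(\theta)\le65^2$ and $e^{kd}>5300$.

If $\theta<3\pi/22$, take $d=3\pi/11$. Then $e^{kd}>12000$ and $C\le e^{-4\theta}\sqrt{K(d+\theta)K(d-\theta)}$. This bound is convex in $\theta$, and is less than $121$ at $\theta=0$ and at $\theta=3\pi/22$.

In both cases $2C/(e^{kd}-1)<1/40$.
\end{proof}

\begin{prop}\label{strip}
Let $\omega$ be a weight, and let $f$ be holomorphic in $\mathbb S$ with $f(\zeta+b)=\kappa f(\zeta)$, $|\kappa|=1$. Then the left side of \eqref{ineq} is at least the right side. It is strictly larger unless $f$ is constant.
\end{prop}

\begin{proof}
\step1 We close the gap gradually. Write $f=\sum c_\xi e^{i\xi\zeta}$, with $\xi$ in a real coset of $k\mathbb Z$. For $0\le t\le h$ put $W=h+p-t$. On $t<|\theta|<h+p$ define
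\[
f_t=\sum c_\xi\frac{\sinh(h+p)\xi}{\sinh W\xi}\,e^{i\xi(\zeta\mp it)},\qquad \omega_t=\omega+\frac1W\int_0^t\bar\omega,\qquad \mathcal E(t)=\iint\frac{|f_t|^2}{\omega_t}.
\]
The left side of \eqref{ineq} is $\mathcal E(0)$. By \eqref{1T} and $\omega_h\le\omega+1$, the right side is at most $\mathcal E(h)$. It suffices to show that $\mathcal E'\le0$, strictly unless $f$ is constant.

Fix $t$, and write $\theta=\pm(t+Wy)$, $x=W\xi$ and $\hat\omega=\omega_t/\bar\omega_t(t)$. Then $u=f_t$ and $v=W\partial_tf_t$ have the form
\[
u=\sum g_xe^{i\xi s}u_\pm,\qquad v=\sum g_xe^{i\xi s}v_\pm,\qquad u_\pm=e^{\mp xy},\quad v_\pm=\frac{xe^{\pm x(1-y)}}{\sinh x}.
\]
Let $\langle\cdot\rangle$ be the mean over $s$ and over the two signs. We have $\partial_t\omega_t=\bar\omega_t(t)/W$ and $\int_0^1\langle|v|^2\rangle dy=\sum|g_x|^2x\coth x$. Hence $-\mathcal E'(t)$ is a positive multiple of
\[
\mathcal F=\bigl\langle|u|^2/\hat\omega\bigr\rangle_{y=0}+\int_0^1\bigl\langle|u/\hat\omega-v|^2\bigr\rangle\,dy-\sum|g_x|^2x\coth x.
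\]

Let $1/r(y)$ be the mean of $\hat\omega$, so that $r(0)=1$. The ratio $K(t/2+\pi/6)/K(t)$ decreases on $[0,\pi/6]$, so $K(t+W/2)/K(t)\le12<e^{2.5}$. From Lemma \ref{ripple}, \eqref{koebe} and the convexity of $\log K$ we get
\begin{gather}
e^{-5y}\le r\le1,\qquad |r\hat\omega-1|\le1/40\qquad(y\le1/2),\label{w1}\\
\hat\omega\le1.025\,e^{\Lambda Wy/p}\qquad(y\le1).\label{w2}
\end{gather}
We will also use the identity
\begin{equation}\label{sq}
\frac12\sum_\pm(ru_\pm-v_\pm)^2=\frac{x^2}{C}+C(r-r_*)^2,\qquad C=\cosh2xy,\quad r_*=\frac{x\cosh x(1-2y)}{C\sinh x}.
\end{equation}
Here $\int_0^{1/2}Cr_*\,dy=\frac12$ and $\int_0^{1/2}x^2C^{-1}dy=\frac x2\gd x$, where $\gd x=\arctan\sinh x$.

\step2 Suppose that every frequency satisfies $|x|\ge0.7$. By \eqref{w1}, for $y\le1/2$ we have $|u/\hat\omega-ru|\le|ru|/39$, and so
\[
|u/\hat\omega-v|^2\ge0.98|ru-v|^2-0.033|ru|^2.
\]
Thus $\mathcal F\ge\sum|g_x|^2\Phi(|x|)$, where
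\[
\Phi(x)=0.9756-x\coth x+\frac12\sum_\pm\int_0^{1/2}\bigl(0.98(ru_\pm-v_\pm)^2-0.033r^2u_\pm^2\bigr)dy.
\]
We check that $\Phi>0$.

Let $0.7\le x\le3.6$. For $0\le r\le1$ one has $0.98(r-r_*)^2-0.033r^2\ge-0.035r_*$. By \eqref{sq},
\[
\frac{\Phi(x)}x\ge\Bigl(0.49\gd x-\frac{0.042}x\Bigr)-\Bigl(\coth x-\frac1x\Bigr).
\]
Both brackets are concave. At $x=0.7,\,2,\,3.6$ the first exceeds $0.257,\,0.616,\,0.731$. The tangent to the second at $1$ is below $0.231,\,0.590$ at $x=0.7,\,2$. Its tangent at $3.5$ is below $0.600,\,0.724$ at $x=2,\,3.6$. So $\Phi>0$ in this range.

Let $x\ge3.6$. Then $v_+\ge2xu_+$ and $v_-/u_-=x\coth x-x\le0.0054$. Use $r\le1$ for the upper sign and $r\ge e^{-5y}$ for the lower one. This gives
\begin{align*}
\Phi(x)&\ge0.97-x+\frac{1-e^{-x}}{4x}\bigl(0.98(2x-1)^2-0.033\bigr)+0.4\int_0^{1/2}e^{2(x-5)y}dy\\
&\ge0.2e^{(x-5)/2}+\frac{0.236}x-0.02x-0.083.
\end{align*}
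The last expression is increasing, and exceeds $0.009$ at $x=3.6$.

\step3 Suppose now that one frequency $x_*=W\xi_*$ has $|x_*|<0.7$. All the others then satisfy $|x|\ge Wk-0.7>5.7$. We may assume that $g_*=g_{x_*}\ge0$. Write
\[
e^{-i\xi_*s}u=g_*u_\pm+\tilde u,\qquad e^{-i\xi_*s}v=g_*v_\pm+\tilde v,\qquad V=\sum_{x\ne x_*}|g_x|^2x\coth x.
\]
By Cauchy--Schwarz, the first term of $\mathcal F$ is at least $g_*^2$.

For $y\le1/2$, multiply $e^{-i\xi_*s}(u/\hat\omega-v)$ by $r\hat\omega$ and average over $s$. The result is $g_*(ru_\pm-v_\pm)$ minus the mean of $(r\hat\omega-1)\tilde v$. Use Cauchy--Schwarz, \eqref{w1}, \eqref{sq} and $|A-B|^2\ge0.9|A|^2-9|B|^2$ to get
\[
\int_0^{1/2}\langle|u/\hat\omega-v|^2\rangle\,dy\ge0.44\,g_*^2\,x_*\gd x_*-0.006V.
\]

For $y\ge1/2$ we keep only the imaginary part of $e^{-i\xi_*s}(u/\hat\omega-v)$, to which $g_*$ does not contribute:
\[
|u/\hat\omega-v|^2\ge0.9(\operatorname{Im}\tilde u)^2/\hat\omega^2-9|\tilde v|^2.
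\]
Here $\int_{1/2}^1\langle|\tilde v|^2\rangle dy\le e^{-5.7}V$. In $\operatorname{Im}\tilde u$ the frequencies $x_*\pm nWk$ interfere, but on each side of the gap one of the two grows and the other decays. Hence
\[
\langle(\operatorname{Im}\tilde u)^2\rangle\ge\tfrac14(1-2e^{-5.7})\sum_{x\ne x_*}|g_x|^2e^{2|x|y}.
\]
Put $d=|x|-\Lambda W/p$. With \eqref{w2} we arrive at
\[
\mathcal F\ge g_*^2\bigl(1+0.44x_*\gd x_*-x_*\coth x_*\bigr)+\sum_{x\ne x_*}|g_x|^2\Bigl(0.21\,\frac{e^{2d}-e^d}{2d}-1.04|x|\Bigr).
\]
The first bracket is at least $(0.4-\frac13)x_*^2$. By Lemma \ref{const}, $d\ge2.7W/p\ge2.7$ and $|x|\le2.57d$. At $d=2.7$ the second bracket exceeds $8.0-7.3$, and $(e^{2d}-e^d)/d^2$ increases from there on. So the second bracket is positive. Therefore $\mathcal F\ge0$, with equality only for constant $f$.
\end{proof}

The conclusions of Propositions \ref{qd} and \ref{strip} are incompatible. This proves Theorem A.

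\section{Bounded nonlinearity}\label{sec:nl}

Assume that $2\le\rho\le4$ and that \eqref{hyp} holds. Put $\alpha=1-1/\rho$, $\alpha_2=1-1/\rho^2$, and
\[
\nu(X)=\tau N(\tau X),\qquad \gamma(X)=-\rho\tau F'(\tau X),\qquad \beta=-G'/G=\gamma/F(\tau X).
\]
Thus $|\nu|\le0.06$, and
\begin{gather*}
\gamma'=-\nu\gamma,\qquad \gamma(X_0)=\lambda E,\qquad \Upsilon(\tau X)^2=\lambda/\gamma(X),\\
(1/\beta)'=\nu/\beta-1/\rho,\qquad \beta_0:=\beta(X_0)=\lambda/X_0.
\end{gather*}
The chain rule applied to \eqref{fix} gives
\begin{align}
N&=G'\,N(G)+\alpha\beta+\nu,\label{recN}\\
S&=G'^2S(G)+\tfrac12\alpha_2\beta^2+\tau^2S(\tau X).\label{recS}
\end{align}

We split $[2,4]$ into six intervals. The entries of Table \ref{tab} are derived below, from left to right. Numerical bounds are obtained by inserting the least favorable values of a row into the stated formula. Lower bounds for $E$ come from $E=X_0^{-\alpha}$.

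\begin{table}[ht]
\footnotesize\setlength{\tabcolsep}{3pt}
\begin{tabular}{c|c|c|c|c|c|c|c|c|c|c}
$\rho$&$\lambda$&$\tau$&$X_0$&$E$&$1/\beta(1)$&$X_1$&$N_1$&$\|Z''\|$&$a_0$&$\mathcal T$\\\hline
2.0--2.3&.390--.459&.172&.652--.708&1.273&1.21--1.73&.49--.61&.46&.38&.39&.98\\
2.3--2.7&.435--.505&.167&.623--.679&1.347&1.04--1.48&.44--.56&.60&.50&.40&.99\\
2.7--3.1&.480--.541&.158&.601--.651&1.412&.93--1.28&.40--.51&.74&.63&.39&.97\\
3.1--3.5&.517--.571&.149&.582--.629&1.471&.85--1.14&.37--.47&.87&.77&.39&.98\\
3.5--3.8&.547--.590&.141&.571--.611&1.511&.82--1.05&.35--.44&.96&.87&.37&.98\\
3.8--4.0&.566--.602&.135&.564--.599&1.537&.79--.99&.33--.42&1.02&.94&.36&.99
\end{tabular}
\medskip
\caption{Ranges are enclosures. Single numbers are upper bounds.}\label{tab}
\end{table}

Along the curve $\lambda^{\rho-1}(\rho+\lambda)=1$, $\lambda$ increases with $\rho$ and $\tau$ decreases, from $0.1716$ to $0.1306$. This gives the upper bounds for $\lambda$ and $\tau$. Also $\rho\tau\le\rho\lambda/(\rho+\lambda)$, a bound which increases in both variables.

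The identity $1-x_0=\rho^{-1}\int_0^{X_0}\gamma$ gives $1/x_0\ge1+0.97\lambda/\rho$. Insert this in the first inequality of \eqref{low} and multiply by $\tau$. The resulting right side increases with $\lambda$ and decreases with $\rho$. It is less than $1$ at the smallest $\rho$ and $\lambda$ of each row. This proves the lower bounds for $\lambda$, and with them $\tau\ge0.099$ and $X_0\le0.708$. The same identity now gives $1/x_0\le1+1.022\lambda/\rho$. The columns $X_0$ and $E$ follow.

Since $\beta\ge\gamma\ge0.958\lambda E$, the function $\beta$ is increasing. Hence, for $X\ge X_0$,
\begin{equation}\label{beta}
\Bigl|\frac1\beta-\frac1{\beta_0}+\frac{X-X_0}\rho\Bigr|\le\frac{0.06(X-X_0)}{\beta_0}.
\end{equation}
In every row $(\beta_0/\rho+0.06)(1-X_0)\le0.16$. So $\log(X_0/X_1)=\int_{X_0}^1\beta$ lies between $\beta_0(1-X_0)$ and $1.09\beta_0(1-X_0)$. This gives the columns $1/\beta(1)$ and $X_1$, as well as $X_1\ge0.6X_0$.

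\begin{lemma}\label{schw}
Let $S_0=\alpha_2\beta_0^2/2$ and $u=1-X/X_0$. Then $S\le(1.85+1.15u)S_0$ on $[0,X_0]$, and $S\le2.05S_0$ on $[X_0,1]$.
\end{lemma}
\begin{proof}
Denote the proposed bound by $\bar S$. It suffices to show that the right side of \eqref{recS}, with $\bar S$ in place of $S$, is at most $\bar S$. Indeed, the positive term $\alpha_2\beta^2/2$ then excludes $\sup S/\bar S>1$. We work in units of $S_0$. The last term of \eqref{recS} is at most $3\tau^2<0.089$.

On $[0,X_0]$ we have $\beta\le\beta_0$ and $|G'|\le\lambda e^{0.06X_0u}(1+1.022\lambda u/\rho)^{\rho-1}$. This gives a convex majorant for the right side. At the endpoints it is at most
\[
1+0.363\cdot2.05+0.089<1.85,\qquad 1+0.92\cdot2.05+0.089<3.
\]
On $[X_0,1]$ use \eqref{beta}, $\bar S(G)\le2.31$ and $|G'|\le\lambda e^{-(\alpha\beta_0-0.06)(X-X_0)}$. The majorant is again convex, and at the endpoints it is at most
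\[
1+0.363\cdot2.31+0.089<2.05,\qquad 1.42+0.231\cdot2.31+0.089<2.05.\qedhere
\]
\end{proof}

By \eqref{recN}, $N(X_0)=(\alpha\lambda/X_0+\nu(X_0))/(1+\lambda)$, which increases with $\lambda$. It follows that $0.535\alpha\lambda\le X_0N(X_0)\le0.31$. Integrate $-N^2/2\le N'\le S$, using $X_0^2S_0=\frac12\alpha\lambda(\lambda+\lambda/\rho)\le0.385\alpha\lambda$. On $[0,X_0]$ this gives
\begin{equation}\label{Nb}
\alpha\lambda\,\phi(u)\le X_0N\le\frac{0.31}{1-0.155u},\qquad \phi(u)=0.535-0.713u-0.222u^2.
\end{equation}
On $[X_0,1]$ it gives $0<N\le N_1:=N(X_0)+2.05S_0(1-X_0)$.

In particular $XN\le0.31$ on $[0,X_0]$, and the negative part of $N$ has integral at most $0.033$. Hence $\Upsilon^{-2}\le1.034E$ on $[\tau,1]$. By convexity, $\Upsilon\le1$.

\begin{proof}[Proof of Theorem B, part i)]
By \eqref{Nb}, $\nu\ge-0.4\tau\alpha\beta_0>-0.056$.

Next, Lemma \ref{schw} gives $-0.0018\le\nu'\le3\tau^2S_0\le0.03$. Suppose that $\nu=0.06$ somewhere. Then $\nu(X)\ge0.058-0.03(1-X)>0$. Consequently $\gamma(1)\le\lambda Ee^{-0.05(1-X_0)}$, and $S\ge\alpha_2(\lambda E)^2/2$ by \eqref{recS}. Taylor's formula for $\Upsilon$ on $[\tau,1]$ yields
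\[
\sqrt E\,e^{-0.025(1-X_0)}\ge\frac1{\Upsilon(\tau)}\ge1+0.029\,\frac{1-\tau}\tau+\frac{\alpha_2}8(\lambda E)^2(1-\tau)^2.
\]
In the six rows the left side is below $1.121$, $1.152$, $1.179$, $1.202$, $1.218$, $1.228$. The right side is above $1.153$, $1.165$, $1.184$, $1.206$, $1.227$, $1.245$. This is a contradiction.

Finally, suppose that $\lambda^{\rho-1}(\rho+\lambda)=1$. Then $u_*=1-\tau\in[0.828,0.87]$. By \eqref{der}, the mean of $F'/F'(\tau X_0)$ over $[\tau X_0,X_0]$ is $\rho\tau/(\lambda(1-\tau))=1$. On the other hand, \eqref{Nb} bounds this ratio by $e^{\alpha\lambda\psi(u)}$, where $\psi(u)=-\int_u^{u_*}\phi$. On $[0,u_*]$ we have $-0.16\le\psi\le0.04$, and the mean of $\psi$ is below $-0.016$. Since $\alpha\lambda\le0.452$, the mean of $e^{\alpha\lambda\psi}$ is at most
\[
1-0.016\,\alpha\lambda+0.51(0.16\,\alpha\lambda)^2<1,
\]
which is again a contradiction.
\end{proof}

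\begin{proof}[Proof of Theorem B, part ii)]
We use the norms $\|e\|_I^2=\int_I|e|^2\Upsilon^2dX$, omitting $I$ when $I=[0,1]$.

\step1 By \eqref{fix}, $|G'|\Upsilon^2=\lambda\Upsilon(G)^2$ and $\tau\Upsilon(X)^2=\varphi'(F(X))\Upsilon(\tau X)^2$. Since $\varphi$ has nonnegative Schwarzian, the maximum of $\varphi'$ on $[-\lambda,1]$ is attained at an endpoint. It equals $\max(\tau,\tau\gamma(1)/\lambda)\le\tau':=1.027\tau E$. Hence
\begin{equation}\label{branches}
\|G'e(G)\|^2=\lambda\|e\|^2_{[X_1,1]},\qquad \|\tau e(\tau X)\|^2\le\tau'\|e\|_{[0,\tau]}^2.
\end{equation}

\step2 Let $Z=F/F'$. Then $Z'=1+NZ$ and $Z''=N+(S+N^2/2)Z$. Integration by parts gives
\[
\|Z''\|^2=\bigl[\Upsilon^2ZN^2\bigr]_0^1+\|(S+N^2/2)Z\|^2.
\]
Here $Z(1)=\rho\tau$ and $Z(0)=-\rho\tau/\gamma(0)$, and $(1-\tau)N(0)=\gamma(0)(\alpha-N(1))$ by \eqref{recN}. On $[X_0,1]$ the function $Z$ is convex. On $[0,X_0]$ we have $|Z|\le e^{0.033}X_0u$ and $X_0^2N^2/2\le0.07$. With Lemma \ref{schw} and Minkowski's inequality,
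\begin{align*}
\|Z''\|^2\le{}&\rho\tau\max_{0\le t\le N_1}\Bigl(t^2+\frac{\lambda(\alpha-t)^2}{(1-\tau)^2}\Bigr)+\frac{(1-X_0)(\rho\tau)^2}3\Bigl(2.05S_0+\frac{N_1^2}2\Bigr)^2\\
&+\frac{0.36}{X_0}\bigl(1.37\alpha_2\lambda^2+0.07\bigr)^2.
\end{align*}
This gives the column $\|Z''\|$.

\step3 Let $\cB w=\kappa w$ with $|\kappa|=1$. Put $v=w/X$, $\mu=v'$, $c=w(1)$, and $e=w''=2\mu+X\mu'$. Then $G^*w=-v(G)/\beta$. Differentiating \eqref{lin} twice, we get
\begin{equation}\label{e}
\kappa e=G'\,(e-\alpha\mu)(G)+\tau e(\tau X)-\frac\nu\beta\,G'\mu(G)-\Bigl(\frac\nu\beta\Bigr)'v(G)-\frac c{\rho\tau}Z''.
\end{equation}
Evaluating \eqref{lin} at $1$, where $w_0=\tau-1$, we get
\begin{equation}\label{c}
c\Bigl(\frac1\tau-\frac1{\beta(1)}-\kappa\Bigr)=\int_\tau^{X_1}\mu+\Bigl(1-\frac1{\beta(1)}\Bigr)\int_{X_1}^1\mu.
\end{equation}

Let $M_0,M_1,M_2$ be the norms of $\mu$ on $[0,\tau]$, $[\tau,X_1]$, $[X_1,1]$. Let $A$ and $B$ be the norms of $e-\alpha\mu$ on $[X_1,1]$ and $[0,\tau]$. Put
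\[
l_1=\sqrt{1.034E(X_1-\tau)},\qquad l_2=\sqrt{1.034E(1-X_1)}.
\]
The integrals in \eqref{c} are bounded by $l_1M_1$ and $l_2M_2$, and $|v(G)|\le|c|+l_2M_2$. Moreover,
\[
|(\nu/\beta)'|\le\frac{0.06}\rho+\frac{3\tau^2S_0+0.0018}{0.958\lambda E}\le0.08.
\]
Now \eqref{branches}--\eqref{c} give
\begin{equation}\label{up}
\|e\|\le\sqrt\lambda\,A+\sqrt{\tau'}\,(B+\alpha M_0)+a_1M_1+a_2M_2,
\end{equation}
where
\begin{gather*}
a_0=\frac{\|Z''\|+0.08\rho\tau}{\rho(1-\tau-\tau/\beta(1))},\qquad a_1=a_0l_1,\\
a_2=\Bigl(a_0\Bigl|1-\frac1{\beta(1)}\Bigr|+0.08\Bigr)l_2+\frac{0.063}{E\sqrt\lambda}.
\end{gather*}

\step4 We have $|e|^2-|e-\alpha\mu|^2=\alpha(4-\alpha)|\mu|^2+\alpha X(|\mu|^2)'$. Integration by parts gives the Hardy identity
\[
\|e\|^2=\|e-\alpha\mu\|^2+\alpha|\mu(1)|^2+\alpha\int_0^1(3-\alpha-XN)|\mu|^2\Upsilon^2dX.
\]
On the three intervals, $XN$ is at most $0.06$, $0.31$ and $N_1$ respectively. Thus
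\[
\|e\|^2\ge A^2+B^2+\alpha(2.94-\alpha)M_0^2+\alpha(2.69-\alpha)M_1^2+\alpha(3-\alpha-N_1)M_2^2.
\]
Applying Cauchy--Schwarz to \eqref{up}, we obtain $\|e\|^2\le\mathcal T\|e\|^2$, where
\[
\mathcal T=\lambda+\frac{2.94\,\tau'}{2.94-\alpha}+\frac{a_1^2}{\alpha(2.69-\alpha)}+\frac{a_2^2}{\alpha(3-\alpha-N_1)}.
\]
The last two denominators increase with $\alpha$. In the last row, for example, $\mathcal T\le0.602+0.287+0.046+0.052$. The table shows that $\mathcal T<1$ in every row. Hence $e=0$ and $\mu=0$. Then $c=0$ by \eqref{c}, and so $w=0$.
\end{proof}

\section{Existence of a hyperbolic fixed point}\label{sec:end}

\begin{proof}[Proof of the Main Theorem]
Suppose that $1$ is not an eigenvalue of $\cB$ at a fixed point $(\rho,F)$. By the implicit function theorem, the nearby fixed points then form a real-analytic curve parametrized by $\rho$.

Lanford's fixed point in fact b) has $\lambda(2+\lambda)<0.96$ and $0.02<\tau N<0.03$ on $[0,\tau]$, so it satisfies \eqref{hyp}. By Theorem B, a fixed point which satisfies \eqref{hyp} can be continued in $\rho$, and \eqref{hyp} persists nearby. By Lemma \ref{compact}, the curve has a limit point at any finite endpoint, and \eqref{hyp} passes to the limit. The curve $F_\rho$ through Lanford's fixed point therefore extends over $[2,4]$ and slightly beyond.

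By Theorem A and Lemma \ref{compact}, the projection $(\rho,F)\mapsto\rho$ of the set of all fixed points with $\rho>4$ is a proper local homeomorphism. It is thus a covering of $(4,\infty)$. By fact c) with $\rho=6$, it has one sheet. So $F_\rho$ extends to all $\rho\ge2$, and it is the only fixed point for $\rho>4$. For $\rho=4$ uniqueness is fact c).

Along this curve the compact operators $D\cR_\rho(F_\rho)$ vary continuously. By Theorems A and B their spectra avoid the unit circle. The total multiplicity of the spectrum outside the circle is therefore constant, and it equals one at $\rho=2$. The corresponding simple eigenvalue $\delta_\rho$ is real and continuous in $\rho$. Since $\delta_2>1$, we have $\delta_\rho>1$ for all $\rho\ge2$.
\end{proof}

\end{document}
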